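\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[left=3.5cm,right=3.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{Mtheorem}{Main Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\tr}{\mathsf{t}}

\begin{document}

\title{Symbolic extensions and the minimal sets of H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a minimal Cantor system is conjugate to a subsystem of a real quadratic H\'enon map if and only if it has a principal symbolic extension and its entropy is less than $\log 2$. Iterates of H\'enon maps remove the bound on the entropy. This gives a converse to the theorem of Yomdin and Buzzi: asymptotic $h$-expansiveness is the only constraint that $\mathcal C^\infty$ smoothness puts on a minimal Cantor set, and any such set which occurs in some dimension already occurs for a polynomial automorphism of the plane.
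\end{abstract}

\maketitle

\section{Introduction}

A minimal Cantor system is a homeomorphism of a Cantor set all of whose orbits are dense. It \textit{embeds} in a map $f$ when it is topologically conjugate to the restriction of $f$ to a compact invariant set. Every minimal Cantor system embeds in a homeomorphism of the sphere. The restrictions that smoothness imposes on topological dynamics are measured by symbolic extensions, that is, by the subshifts over a finite alphabet which factor onto a given system.

The necessary conditions coming from this theory are now known. Using the work of Y.~Yomdin \cite{Yom}, J.~Buzzi \cite{Buz} proved that $\mathcal C^\infty$ maps are asymptotically $h$-expansive. This property is equivalent to the existence of a \textit{principal} symbolic extension, in which each invariant measure has the same entropy as its image \cite{BFF,BD}. In finite smoothness T.~Downarowicz and S.~Newhouse \cite{DN} showed that principal extensions may fail to exist, and conjectured that some symbolic extension always does. This was established in dimension one \cite{DM}, on surfaces \cite{Bur12}, and by D.~Burguet and G.~Liao for three-dimensional diffeomorphisms \cite{BL}. C.~Luo and D.~Yang \cite{LY} have recently proved it in every dimension.

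Here we ask whether the condition of Yomdin and Buzzi is also sufficient, and whether low dimension or analyticity add further restrictions. For expansive systems the answer comes from Krieger's embedding theorem \cite{Kri}: a mixing horseshoe contains every infinite minimal subshift of smaller entropy. This is, for instance, how subshifts with prescribed entropy functions are placed in smooth systems (compare \cite{LT}). A non-expansive system does not fit in any hyperbolic set. In rigid families, the realization results we know of concern particular classes of zero entropy, such as odometers for H\'enon-like maps \cite{GST,CLM} and generalized odometers for unimodal maps \cite{BKS,CR}. We obtain a complete answer for minimal Cantor systems. By a H\'enon map we mean
$$H_{a,b}(x,y)=(a-x^2-by,\ x),\qquad a,b\in\R,\ b\neq 0 .$$

\begin{Mtheorem}
For a minimal Cantor system $(X,T)$ the following properties are equivalent:
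\begin{itemize}
\item[(i)] $(X,T)$ embeds in a $\mathcal C^\infty$ diffeomorphism of some compact manifold;
\item[(ii)] $(X,T)$ is asymptotically $h$-expansive;
\item[(iii)] $(X,T)$ has a symbolic extension which is two-to-one above a single orbit and one-to-one above all other points;
\item[(iv)] $(X,T)$ embeds in an iterate of a H\'enon map.
\end{itemize}
Moreover $(X,T)$ embeds in a H\'enon map if and only if it has these properties and $\htop(T)<\log 2$.
\end{Mtheorem}

Systems of zero entropy are asymptotically $h$-expansive, so every minimal Cantor system of zero entropy embeds in a H\'enon map. The Main Theorem follows from a version of Krieger's theorem at a homoclinic tangency. The definitions are given in Section \ref{sec:pre}. There is no assumption on eigenvalues or on thickness, and area preserving families are allowed.

\begin{theorem}\label{unf}
Let $(f_a)$ be a family of $\mathcal C^3$ surface diffeomorphisms which unfolds, at $a=0$, a quadratic homoclinic tangency of a mixing hyperbolic set $\Lambda$. Let $(X,T)$ be an asymptotically $h$-expansive minimal Cantor system with $\htop(T)<\htop(f_0|_\Lambda)$. Then $(X,T)$ embeds in $f_a$ for parameters $a$ arbitrarily close to $0$.
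\end{theorem}

Tangencies cannot be avoided, since diffeomorphisms away from them are $h$-expansive \cite{LVY}. The difficulty is that $X$ carries information at infinitely many scales, while we have one real parameter and no local perturbations. We therefore concentrate all the lack of expansiveness of $X$ at one point $x_*$, which is sent to a tangency. An orbit passing close to a quadratic tangency can choose between two nearby transverse intersections, and this choice stores one bit. Closer passages store bits at smaller scales, but they are rarer. Asymptotic $h$-expansiveness is what allows rarer and rarer bits to record finer and finer scales of $X$.

The coding uses Krieger's markers scale after scale, in the spirit of \cite{BFF,Bur17}. We describe orbit segments by boundary values at both ends. This goes back to L.~Shilnikov, and our way of gluing them is a simple case of the parabolic composition of J.~Palis and J.-C.~Yoccoz \cite{PY}. Producing new tangencies from old ones is also classical \cite{PT,GTS}. Section \ref{sec:pas} contains the geometric ingredient, a renormalization step which accepts an arbitrary sequence of returns to the tangency. In the last section we combine it with the coding and prove both theorems.

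\section{Preliminaries}\label{sec:pre}

\subsection{Asymptotic $h$-expansiveness and a coding lemma}
Let $(X,T)$ be a minimal Cantor system. All partitions of $X$ are finite and clopen. We write $\mathcal P^n=\bigvee_{0\le t<n}T^{-t}\mathcal P$, and we call \textit{$\mathcal P$-itinerary} of $x$ the sequence of atoms containing $T^tx$, $t\in\Z$. Following M.~Misiurewicz \cite{Mis}, let
$$h(\mathcal P|\mathcal Q)=\lim_{n}\frac1n\log\max_{Q\in\mathcal Q^n}\sharp\{P\in\mathcal P^n:\ P\cap Q\neq\emptyset\},\qquad h(T|\mathcal Q)=\sup_{\mathcal P}h(\mathcal P|\mathcal Q).$$
The number $h(T|\mathcal Q)$ equals $\htop(T)$ for the trivial partition, and it does not increase when $\mathcal Q$ is refined. The system is \textit{asymptotically $h$-expansive} when $\inf_{\mathcal Q}h(T|\mathcal Q)=0$. For general compact systems one uses open covers in place of partitions. The property passes to subsystems and implies the existence of a measure of maximal entropy \cite{Mis}.

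By minimality, every orbit visits a nonempty clopen set $F$ with bounded gaps, and the first return map is a homeomorphism of $F$. As $T$ has no periodic point, the return times to $F$ are uniformly large when $F$ has small diameter. We say that a clopen set $Z$ has \textit{density at least $d$} if, for all large $n$, every orbit segment of length $n$ visits $Z$ at least $dn$ times.

\begin{lemma}\label{code}
Let $Z$ be a clopen set of density at least $d>0$. Let $\mathcal P,\mathcal Q$ be partitions and $\mathcal A$ a finite set with $h(\mathcal P|\mathcal Q)<d\log(\sharp\mathcal A-1)$. Then there is a locally constant map $\kappa:Z\to\mathcal A$ such that the $\mathcal P$-itinerary of a point is determined by its $\mathcal Q$-itinerary, its times of visit to $Z$, and the values of $\kappa$ at these visits.
\end{lemma}

\begin{proof}
Reserve one element $\star$ of $\mathcal A$. For $n$ large and $Q\in\mathcal Q^n$, we may label the atoms of $\mathcal P^n$ which meet $Q$ by distinct words of length $\lceil dn\rceil-1$ over $\mathcal A\setminus\{\star\}$. Choose a nonempty clopen set $G\subset Z$ with large return times, and put $\kappa=\star$ on $G$. For $x\in G$ with return time $n$, at least $\lceil dn\rceil-1$ of the points $Tx,\dots,T^{n-1}x$ lie in $Z$. On these points we write the label of the atom of $\mathcal P^n$ containing $x$, relative to the atom of $\mathcal Q^n$ containing $x$. We complete it with a fixed letter different from $\star$. This defines $\kappa$ on $Z$. The occurrences of $\star$ cut an orbit into its returns to $G$, and on each return the label and the $\mathcal Q$-itinerary give the $\mathcal P$-itinerary.
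\end{proof}

\subsection{Unfoldings of homoclinic tangencies}
Let $(f_a)$ be a family of $\mathcal C^3$ diffeomorphisms of a surface $S$, depending continuously on a real parameter $a$ for the $\mathcal C^3$ topology on compact sets. We say that it \textit{unfolds at $a=0$ a quadratic homoclinic tangency of $\Lambda$} when:
\begin{itemize}
\item[(H1)] $\Lambda$ is a compact topologically mixing hyperbolic set of saddle type for $f_0$, and it contains a fixed point $p$;
\item[(H2)] an arc of $W^u(p)$ and an arc of $W^s(p)$ have a quadratic tangency at a point $q$;
\item[(H3)] arbitrarily close to $0$ there are parameters for which the continuations of these arcs cross near $q$, and parameters for which they are disjoint near $q$.
\end{itemize}
The point $q$ does not belong to $\Lambda$. The family $(f_a^n)$ satisfies the same hypotheses for every $n\geq1$.

\begin{lemma}\label{henon}
Let $h<\log2$. For every small enough $b\neq0$, the family $a\mapsto H_{a,b}$ unfolds at some parameter a quadratic homoclinic tangency of a mixing hyperbolic set with entropy larger than $h$.
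\end{lemma}

\begin{proof}
Let $Q_a(x)=a-x^2$, so that $H_{a,0}(x,y)=(Q_a(x),x)$. Consider the points of $[-2,2]$ whose $Q_2$-orbit never takes $R$ consecutive negative values. They form a compact expanding set which contains the positive fixed point. It is conjugate to a mixing subshift of finite type, whose entropy exceeds $h$ for $R$ large. This set persists for $a$ in an interval $[a_1,2]$ with $a_1<2$.

Let $g_\pm(x)=\pm\sqrt{a-x}$, let $x_a$ be the positive fixed point of $Q_a$, and put $\zeta_L(a)=g_+g_-^L(x_a)$. We have $\zeta_L(2)<2$. When $L\to\infty$, $\zeta_L(a_1)$ tends to $(1+\sqrt{1+4a_1})/2>a_1$. Fix $L$ so large that $a-\zeta_L(a)$ has opposite signs at $a_1$ and at $2$. For the fixed point $(x_a,x_a)$ of $H_{a,0}$, the arc $\{x=a-y^2,\ |y|\le\frac12\}$ is an immersed forward image of a piece of the local unstable manifold. The arc $\{x=\zeta_L(a),\ |y|\le\frac12\}$ is a transverse preimage of the local stable manifold.

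We now use the persistence of hyperbolic sets and of their local invariant manifolds at $b=0$ (see \cite{vS} and \cite[Chapter 6]{PT}). For small $b\neq0$ and all $a\in[a_1,2]$, the continuation of the fixed point lies in a mixing hyperbolic set of $H_{a,b}$ with entropy larger than $h$. The two arcs persist as graphs over $y$. They are $\mathcal C^2$-close to the arcs above and analytic in $(a,y)$. Their difference is strictly concave in $y$, and its maximum is an analytic function of $a$ with opposite signs at $a_1$ and at $2$. This function changes sign at an isolated zero, where (H2) and (H3) hold.
\end{proof}

\subsection{Chains of contractions}
Let $I$ be a compact interval. Products of intervals carry the maximum norm. The functions below depend on a parameter $a$ in a compact interval, which is usually omitted. We denote by $\|\cdot\|_2$ the supremum over $a$ of the $\mathcal C^2$ norm in the other variables.

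Fix $\theta<1$. A \textit{chain} of length $n\ge2$ is a sequence of $\theta$-Lipschitz $\mathcal C^3$ maps
$$r_i:K_{i-1}\times K_i\times K_{i+1}\to K_i,\qquad 0<i<n,$$
where the $K_i$ are compact intervals or squares and $K_0=K_n=I$. A \textit{solution} with boundary values $(v,v')\in I^2$ is a sequence $z_i\in K_i$ satisfying
$$z_0=v,\qquad z_n=v',\qquad z_i=r_i(z_{i-1},z_i,z_{i+1})\quad\text{for }0<i<n .$$
We also allow $n=\infty$, in which case $v$ is the only boundary value. The next lemma is proved in the Appendix.

\begin{lemma}\label{chain}
Consider the chains made from a given finite set of maps. Assume that these maps are continuous in $a$ and bounded in $\mathcal C^3$ uniformly in $a$.
\begin{itemize}
\item[(i)] A chain has a unique solution with given boundary values. Each $z_i$ is a $1$-Lipschitz $\mathcal C^2$ function of these values, and it depends continuously on $a$ for the $\mathcal C^2$ topology. Its second derivatives are bounded in terms of $\theta$ and of the second derivatives of the $r_i$ only. For finite chains the $z_i$ are bounded in $\mathcal C^3$.
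\item[(ii)] Let $(z_i^\infty(v))$ be the solution of an infinite chain $(r_i)_{i\geq1}$. For every $\vep>0$ there is $m$ such that $\|z_1-z_1^\infty\|_2\le\vep$ for every chain which begins with $r_1,\dots,r_m$.
\end{itemize}
The same statements hold at the other end, for chains which are infinite to the left.
\end{lemma}

\section{Passages through a tangency}\label{sec:pas}

In this section $(f_a)$ satisfies (H1)--(H3). We use smooth coordinates $(v,w)$ centered at $q$, in which the common tangent of the two arcs is horizontal. We call $v$ the abscissa. The interval $I$ will be a small compact neighborhood of $0$.

A \textit{passage} of duration $n$ over a compact parameter interval $J$ is a pair $P=(A_P,B_P)$ of continuous functions on $J\times I^2$, bounded in $\mathcal C^3(I^2)$, such that
$$f_a^n\big(v,A_P(v,v')\big)=\big(v',B_P(v,v')\big).$$
Thus $P$ provides an orbit segment with any prescribed initial and final abscissas $v$ and $v'$. We call it the \textit{orbit of $P$} with boundary values $(v,v')$.

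For long passages the initial point will hardly depend on $v'$, and the final point will hardly depend on $v$. The following definition describes the limiting curves. Let $\mathcal U\subset\mathcal C^2(I)$ be the open set of functions $e$ with $e''<-1$ on $I$ and $e<0$ on $\partial I$. A \textit{model} over $J$ is a triple $(A^\cc,A^\tr,B)$ of continuous maps from $J$ to $\mathcal C^2(I)$, such that the functions $e^\cc=B-A^\cc$ and $e^\tr=B-A^\tr$ satisfy:
\begin{itemize}
\item $e^\cc,e^\tr\in\mathcal U$ for all $a\in J$;
\item $\max_I e^\tr>0$ for all $a\in J$;
\item $a\mapsto\max_I e^\cc$ takes both positive and negative values on $J$.
\end{itemize}
The letters $\tr$ and $\cc$ stand for transverse and critical. The graph of $B$ always crosses that of $A^\tr$ twice, while it unfolds a tangency with that of $A^\cc$. For $\sigma\in\{\cc,\tr\}$, a passage $P$ is \textit{of type $\sigma$ with accuracy $\vep$} when
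$$\|A_P(v,v')-A^\sigma(v)\|_2\le\vep\quad\text{and}\quad\|B_P(v,v')-B(v')\|_2\le\vep .$$

\begin{lemma}\label{model}
Let $A^+,A^-,B$ be continuous maps from $J$ to $\mathcal C^2(I)$. Assume that $B-A^\pm\in\mathcal U$, that $A^+-A^-$ does not vanish on $J\times I$, and that each of the two functions $a\mapsto\max_I(B-A^\pm)$ takes both signs. Let $\gamma>0$. Then, after renaming $A^+,A^-$ as $A^\cc,A^\tr$ in a suitable order and shrinking $J$, we get a model with $|\max_I e^\cc|\le\gamma$.
\end{lemma}

\begin{proof}
The difference $A^+-A^-$ has constant sign. Let $A^\cc$ be the larger of the two functions. For $\gamma'\in(0,\gamma]$ small enough, we have $e^\tr\geq e^\cc+2\gamma'$, and $\max_Ie^\cc$ takes both values $\pm\gamma'$. Choose a subinterval of $J$ on which $\max_Ie^\cc$ goes from one of these values to the other without leaving $[-\gamma',\gamma']$.
\end{proof}

\subsection{The first model}
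A \textit{loop} of length $N$ is a sequence $\xi_0,\dots,\xi_N$ in $\Lambda$ with $\xi_0=\xi_N=p$. Given a set $\mathcal A$ of loops and an integer $n_1$, a sequence $(\xi_t)_{0\le t\le n}$ with $n>2n_1$ is \textit{admissible} if it is a concatenation of loops in $\mathcal A$ and of steps from $p$ to $p$, and if $\xi_t=p$ for $t\le n_1$ and for $t\geq n-n_1$.

\begin{prop}\label{first}
Let $0<h<\htop(f_0|_\Lambda)$. For suitable coordinates $(v,w)$ and a suitable interval $I$, there are a model over an interval $J$ arbitrarily close to $0$, integers $N$ and $n_1$, a finite set $\mathcal A$ of at least $e^{hN}+1$ loops of length $N$, and compact sets $R_\xi\subset S$ for $\xi\in\Lambda$, with the following properties.
\begin{itemize}
\item[(i)] For distinct loops $(\xi_t),(\xi'_t)$ in $\mathcal A$, there is $t$ with $R_{\xi_t}\cap R_{\xi'_t}=\emptyset$.
\item[(ii)] Each admissible sequence $(\xi_t)_{0\le t\le n}$ defines a passage of duration $n$ over $J$. Its orbits lie in $R_{\xi_t}$ at the times $n_1\le t\le n-n_1$. Their endpoints lie in a compact set $V$, and their other points lie in a compact set disjoint from $V$. Each point of the orbit is a $C_0$-Lipschitz function of $(v,v')$. The two compact sets and $C_0$ do not depend on the sequence.
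\item[(iii)] There are $l\geq n_1$ and distinct loops $\omega^\cc,\omega^\tr\in\mathcal A$ such that, for every $\vep>0$, the following holds for $m$ large enough. If $n>2m$ and an admissible sequence equals $p$ on $[0,m]\cup[n-m,n]$, except for the loop $\omega^\sigma$ starting at time $l$, then its passage is of type $\sigma$ with accuracy $\vep$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $h'>h$ and $\rho>0$ such that $\Lambda$ contains an $(n,4\rho)$-separated set of cardinality at least $e^{h'n}$ for all large $n$.

We first recall the charts used in the proof of the shadowing lemma. Take a smooth adapted metric and unit vectors $e^u_\xi,e^s_\xi$ spanning the unstable and stable lines at $\xi\in\Lambda$. Let $R_\xi$ be the image of $K=[-\eta,\eta]^2$ by $\chi_\xi(u,s)=\exp_\xi(ue^u_\xi+se^s_\xi)$. When $\eta$, $|a|$ and $d(f_0\xi,\xi')$ are small, the derivative of $\chi_{\xi'}^{-1}f_a\chi_\xi$ is uniformly close to a diagonal hyperbolic matrix. Hence there is $\theta<1$ such that, for $\eta$ small, for $\delta\ll\eta$, and for $|a|,\,d(f_0\xi,\xi')\le\delta$,
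\begin{equation}\label{cross}
f_a\big(\chi_\xi(u,s)\big)=\chi_{\xi'}(u',s')\iff (u,s')=\Gamma_{\xi,\xi'}(u',s),
\end{equation}
where $\Gamma_{\xi,\xi'}:K\to K$ is a $\theta$-Lipschitz $\mathcal C^3$ map. We take $\eta$ so small that the $R_\xi$ have diameter less than $\rho$ and stay away from $q$, and that the local invariant manifolds of $p$ in $R_p$ have slope less than $\theta/4$ with respect to the axes.

Any two points of $\Lambda$ are joined by a $\delta$-pseudo-orbit of bounded length. So, for $N$ large, separated orbit segments can be completed into at least $e^{hN}+1$ loops of length $N$ which are $\delta$-pseudo-orbits, and any two of them are more than $4\rho$ apart at some time. At most one of them stays within $2\rho$ of $p$. We discard it and add the constant loop. This gives $\mathcal A$ and (i).

Choose $n_0$ such that $f_0^nq$ lies in the interior of $R_p$ for $|n|\geq n_0$. Choose a compact neighborhood $V$ of $q$ which is disjoint from the closure of $\bigcup_\xi R_\xi$ and from $f_0^nV$ for $0<|n|\le n_0$. The vertical axis is transverse at $q$ to both invariant manifolds. By the inclination lemma, for $n_1$ large it contains a small arc around $q$ with the following property. Its iterates of orders $n_0,\dots,n_1-1$ lie in the interior of $R_p$, and its iterate of order $n_1$ crosses $R_p$ and is $\mathcal C^1$-close to $W^u_{loc}(p)$. This persists for the vertical line of abscissa $v$ and for $f_a$, when $v$ and $a$ are small. The last iterate then meets $R_p$ in a graph $s=\beta(u,v)$ with $|\partial_u\beta|\le\theta/2$. In the same way, $f_a^{-n_1}$ sends a small arc of the vertical line of abscissa $v'$ across $R_p$, as a graph $u=\alpha(s,v')$ with $|\partial_s\alpha|\le\theta/2$. After a linear rescaling of $v$, the maps $\alpha$ and $\beta$ are $\theta$-Lipschitz.

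Let $A^+$ and $B$ be the functions whose graphs are the continuations of the stable and unstable arcs through $q$. By (H2) we can multiply $w$ by a nonzero constant so that $(B-A^+)''(0)=-2$ at $a=0$. We take $I$ small, and then a small compact neighborhood $J$ of $0$. The above properties then hold on $J\times I$, and $B-A^+\in\mathcal U$. By (H3), $\max_I(B-A^+)$ takes both signs on $J$.

Given an admissible sequence, consider the equations (\ref{cross}) linking points $(u_t,s_t)\in K$ for $n_1\le t\le n-n_1$, together with
$$s_{n_1}=\beta(u_{n_1},v),\qquad u_{n-n_1}=\alpha(s_{n-n_1},v').$$
They form a chain, made from finitely many maps. Its solution is an orbit segment, which we extend by $n_1$ iterates on each side. The endpoints lie in $V$ and have abscissas $v$ and $v'$. So (ii) follows from Lemma \ref{chain} (i).

The infinite chain of the constant sequence yields points whose forward orbit ends in the local stable manifold of the fixed point. Its initial points thus form the graph of $A^+$. Similarly the constant chain which is infinite to the left yields $B$. Fix a nonconstant loop in $\mathcal A$. Let $A^-$ be given in the same way by the infinite sequence which equals $p$ except for this loop at time $l$. By Lemma \ref{chain} (ii), $\|A^--A^+\|_2$ tends to $0$ as $l\to\infty$. By (i) the points $(v,A^+(v))$ and $(v,A^-(v))$ have different forward orbits, so $A^+-A^-$ does not vanish. For $l$ large, Lemma \ref{model} gives the model, and it names these two loops $\omega^\cc$ and $\omega^\tr$. Item (iii) follows from Lemma \ref{chain} (ii), applied at both ends.
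\end{proof}

\subsection{Renormalization}
We now show that accurate passages can be glued in two ways at each transverse junction. Near a critical junction, the glued passages are described by a new model.

\begin{prop}\label{ren}
Let $(A^\cc,A^\tr,B)$ be a model over $J$, let $\bar v=\bar v(a)$ be the maximum point of $e^\tr$, and let $\gamma>0$. There is $\vep>0$ such that the following holds for every finite set $\Pi$ of passages over $J$, each of type $\cc$ or $\tr$ with accuracy $\vep$.
\begin{itemize}
\item[(i)] Let $P_0,\dots,P_{n-1}\in\Pi$, where $P_1,\dots,P_{n-1}$ are of type $\tr$, and let $\omega_1,\dots,\omega_{n-1}$ be signs. There is a passage
$$P=[P_0\,\omega_1\,P_1\cdots\omega_{n-1}\,P_{n-1}]$$
whose orbit with boundary values $(v_0,v_n)$ is the concatenation of the orbits of the $P_i$ with boundary values $(v_i,v_{i+1})$. For $0<i<n$ the number $v_i$ is a $1$-Lipschitz function of $(v_0,v_n)$, and
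\begin{equation}\label{junction}
\operatorname{sign}(v_i-\bar v)=\omega_i,\qquad |e^\tr(v_i)|\le\min\Big(\gamma,\tfrac12e^\tr(\bar v)\Big).
\end{equation}
\item[(ii)] Let $(P_i^*)_{i\in\Z}$ be a sequence in $\Pi$, with $P_0^*$ of type $\cc$ and all other terms of type $\tr$. There are distinct signs $\omega^\cc,\omega^\tr$ and a model $(\hat A^\cc,\hat A^\tr,\hat B)$ over an interval $\hat J\subset J$, with
\begin{equation}\label{close}
\|\hat e^\cc-e^\cc\|_2\le\gamma,\qquad\|\hat e^\tr-e^\cc\|_2\le\gamma,\qquad|\max_I\hat e^\cc|\le\gamma,
\end{equation}
such that, for every $\hat\vep>0$, the following holds for $m$ large enough. Let $P$ be as in (i) with $n>2m$, and assume that
\begin{gather*}
P_i=P_i^*\ \text{ for }0\le i<m,\qquad P_{n-i}=P^*_{-i}\ \text{ for }0<i\le m,\\
\omega_1=\omega^\sigma,\qquad\omega_i=+\ \text{ for }1<i<m\text{ and for }n-m\le i<n.
\end{gather*}
Then $P$ is of type $\sigma$ with accuracy $\hat\vep$ for the new model.
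\end{itemize}
\end{prop}

\begin{proof}
Let $P',P''\in\Pi$, with $P''$ of type $\tr$. The orbit of $P'$ with boundary values $(v_-,v)$ ends where the orbit of $P''$ with boundary values $(v,v_+)$ begins if and only if
$$E(v_-,v,v_+):=B_{P'}(v_-,v)-A_{P''}(v,v_+)=0 .$$
We have $\|E-e^\tr(v)\|_2\le2\vep$. The function $e^\tr$ is strictly concave, positive at $\bar v$ and negative on $\partial I$. So it has one simple zero on each side of $\bar v$. Since $J$ is compact, for $\vep$ small the same holds for $E(v_-,\cdot,v_+)$. Its zeros $r^-<\bar v<r^+$ satisfy $|e^\tr(r^\pm)|\le2\vep$, and $|\partial_vE|$ is bounded below there by a constant which depends only on the model. All derivatives of $E$ of order one or two which involve $v_-$ or $v_+$ are $O(\vep)$. By the implicit function theorem, the maps $r^\pm(v_-,v_+)$ are bounded in $\mathcal C^3$, and their first and second derivatives are $O(\vep)$. We take $\vep$ so small that these derivatives are at most $1/4$, and that $2\vep\le\min(\gamma,\frac12e^\tr(\bar v))$ on $J$.

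In the situation of (i), let $r_i$ be the map $r^{\omega_i}$ associated with the pair $(P_{i-1},P_i)$. The equations $v_i=r_i(v_{i-1},v_{i+1})$ form a chain with $\theta=1/2$. By Lemma \ref{chain} (i), its solution defines the required passage:
\begin{equation}\label{glue}
A_P(v_0,v_n)=A_{P_0}(v_0,v_1),\qquad B_P(v_0,v_n)=B_{P_{n-1}}(v_{n-1},v_n).
\end{equation}

We turn to (ii). Consider the infinite chain given by $P_0^*,P_1^*,\dots$, with $\omega_1=\pm$ and all other signs equal to $+$. Let $v_1^\pm(v)$ be the first term of its solution. Consider also the chain which is infinite to the left, given by $\dots,P^*_{-2},P^*_{-1}$ with all signs equal to $+$. Let $v_{-1}(v)$ be the last term of its solution. We put
$$\hat A^\pm(v)=A_{P_0^*}\big(v,v_1^\pm(v)\big),\qquad\hat B(v)=B_{P^*_{-1}}\big(v_{-1}(v),v\big).$$
By Lemma \ref{chain} (i), the first two derivatives of $v_1^\pm$ and $v_{-1}$ are bounded by a universal constant. As $P_0^*$ is of type $\cc$, there is a universal constant $C$ with
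$$\|\hat A^\pm-A^\cc\|_2\le C\vep,\qquad\|\hat B-B\|_2\le C\vep .$$
So, for $\vep$ small in terms of the model and of $\gamma$, the two functions $\hat B-\hat A^\pm$ belong to $\mathcal U$ and are $\gamma$-close to $e^\cc$, and their maxima take both signs on $J$.

If $N$ is the duration of $P_0^*$, then $f_a^N$ sends $(v,\hat A^\pm(v))$ to a point of abscissa $v_1^\pm(v)$. Since $v_1^-<\bar v<v_1^+$, the function $\hat A^+-\hat A^-$ does not vanish. Lemma \ref{model} now provides a model satisfying (\ref{close}), and it names the two signs $\omega^\cc$ and $\omega^\tr$. The last assertion follows from (\ref{glue}) and Lemma \ref{chain} (ii), applied at both ends.
\end{proof}

\section{Proof of the Main Theorem}

Let $(f_a)$ and $(X,T)$ be as in Theorem \ref{unf}. Fix a point $x_*\in X$ and a number $h$ with $\htop(T)<h<\htop(f_0|_\Lambda)$.

\subsection{The inductive construction}
For each $k\geq1$ we choose the following objects, in this order.
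\begin{itemize}
\item[(a)] A model over an interval $J_k$, with $J_{k+1}\subset J_k$. We write $e_k^\cc$, $e_k^\tr$ and $\bar v_k$ for its data. We let $\vep_k$ be given by Proposition \ref{ren} for this model and $\gamma=2^{-k}$.
\item[(b)] A clopen neighborhood $F_k$ of $x_*$ of diameter less than $1/k$, with $F_{k+1}\subset F_k$, and a clopen set $Z_k$. We denote by $T_k$ the first return map to $F_k$, and by $M_k$ the largest return time to $F_k$ under $T$.
\item[(c)] A partition $\mathcal P_k$ of diameter less than $1/k$ such that
\begin{equation}\label{tail}
h(T|\mathcal P_k)<\frac1{4M_k}.
\end{equation}
It exists because $(X,T)$ is asymptotically $h$-expansive. We let $\mathcal P_0$ be trivial.
\item[(d)] A map $\kappa_k$ on $Z_k$, given by Lemma \ref{code} for $\mathcal P=\mathcal P_k$ and $\mathcal Q=\mathcal P_{k-1}$.
\item[(e)] For $x\in F_k$ and $\sigma\in\{\cc,\tr\}$, a passage $P^k_{x,\sigma}$ over $J_k$ of type $\sigma$ with accuracy $\vep_k$. It is locally constant in $x$, and its duration is the return time of $x$ to $F_k$ under $T$.
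\end{itemize}

\smallskip
\noindent\textit{First step.} The first model is that of Proposition \ref{first}. Let $m>l+N$ be given by item (iii) of that proposition for $\vep=\vep_1$. For a small clopen neighborhood $F_1$ of $x_*$ with return time function $n(\cdot)$, let
$$Z_1=\{T^tx:\ x\in F_1,\ t\in\{m,m+N,m+2N,\dots\},\ t+N\le n(x)-m\}.$$
Choose $d<1/N$ with $\htop(T)<dhN$. When $F_1$ is small enough, $Z_1$ has density at least $d$. We fix such an $F_1$ and choose $\mathcal P_1$. Since $h(\mathcal P_1|\mathcal P_0)\le\htop(T)<d\log(\sharp\mathcal A-1)$, Lemma \ref{code} gives $\kappa_1:Z_1\to\mathcal A$.

For $x\in F_1$ and $\sigma\in\{\cc,\tr\}$, define an admissible sequence $W^1_{x,\sigma}=(\xi_t)_{0\le t\le n(x)}$ as follows. The loop $\omega^\sigma$ starts at time $l$. The loop $\kappa_1(T^tx)$ starts at each time $t$ with $T^tx\in Z_1$. Elsewhere the sequence equals $p$. We let $P^1_{x,\sigma}$ be the passage of this sequence. It satisfies (e) by the choice of $m$.

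\smallskip
\noindent\textit{From $k$ to $k+1$.} The passages $P^k_{x,\sigma}$ form a finite set. We apply Proposition \ref{ren} (ii) to the sequence
$$P_0^*=P^k_{x_*,\cc},\qquad P_i^*=P^k_{T_k^ix_*,\tr}\quad\text{for }i\neq0.$$
It provides the next model and two signs $\omega^\cc,\omega^\tr$. This determines $\vep_{k+1}$, and we let $m\geq2$ correspond to $\hat\vep=\vep_{k+1}$. We take $F_{k+1}$ so small that the return times $n(x)$ to $F_{k+1}$ under $T_k$ are at least $10m$, and that
\begin{equation}\label{window}
P^k_{T_k^ix,\sigma}=P^k_{T_k^ix_*,\sigma}\qquad\text{for all }x\in F_{k+1},\ |i|\le m,\ \sigma\in\{\cc,\tr\}.
\end{equation}
Let
$$Z_{k+1}=\{T_k^ix:\ x\in F_{k+1},\ i\in\{m,m+2,m+4,\dots\},\ i+2\le n(x)-m\}.$$
The return of $x$ to $F_{k+1}$ visits $Z_{k+1}$ at least $n(x)/3$ times, and it lasts at most $M_kn(x)$ iterates of $T$. So $Z_{k+1}$ has density at least $d=1/(4M_k)$. We choose $\mathcal P_{k+1}$. By (\ref{tail}) we have $h(\mathcal P_{k+1}|\mathcal P_k)<d<d\log3$, and Lemma \ref{code} gives $\kappa_{k+1}:Z_{k+1}\to\{+,-\}^2$.

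For $x\in F_{k+1}$ and $\sigma\in\{\cc,\tr\}$, define a sequence of signs $W^{k+1}_{x,\sigma}=(\omega_i)_{0<i<n}$, with $n=n(x)$, as follows. We put $\omega_1=\omega^\sigma$. We put $(\omega_i,\omega_{i+1})=\kappa_{k+1}(T_k^ix)$ when $T_k^ix\in Z_{k+1}$. All other signs are $+$. Finally we let
\begin{equation}\label{next}
P^{k+1}_{x,\sigma}=\big[P^k_{x,\cc}\ \omega_1\ P^k_{T_kx,\tr}\cdots\omega_{n-1}\ P^k_{T_k^{n-1}x,\tr}\big].
\end{equation}
By (\ref{window}), applied to $x$ and to $T_k^nx$, this passage satisfies the conditions of Proposition \ref{ren} (ii). So (e) holds and the induction is complete.

\subsection{The symbolic extension}
For $x\in F_k$ we put $\sigma_k(x)=\cc$ if $x\in F_{k+1}$, and $\sigma_k(x)=\tr$ otherwise. We write $W^k_x$ and $P^k_x$ for $W^k_{x,\sigma_k(x)}$ and $P^k_{x,\sigma_k(x)}$. By (\ref{next}), the passage $P_x^{k+1}$ is glued from the passages $P^k_{T_k^ix}$.

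Each point of $X\setminus\{x_*\}$ now receives a \textit{letter} from a finite alphabet. A point outside $F_1$ is written $T^tx$, where $x$ is its last visit to $F_1$. Its letter is the term $\xi_t\in\Lambda$ of $W^1_x$. A point of $F_k\setminus F_{k+1}$ is written $T_k^ix$, where $x$ is its last visit to $F_{k+1}$. Its letter is the sign $\omega_i$ of $W^{k+1}_x$. The letter is locally constant on $X\setminus\{x_*\}$. A \textit{name} of $x$ is the sequence of the letters of the points $T^tx$, $t\in\Z$, where either sign is allowed at $x_*$.

\begin{lemma}\label{name}
Two points with a common name are equal. Consequently $(X,T)$ satisfies item (iii) of the Main Theorem.
\end{lemma}

\begin{proof}
The visits to $F_1$ are the times at which the name shows a sign. Assume that the name determines the visits to $F_1,\dots,F_k$. The value of $\sigma_k$ at a visit to $F_k$ can then be read from the name. For $k=1$ it is given by the loop which starts $l$ steps later. For $k\geq2$ it is given by the sign at the next visit to $F_{k-1}$, and this visit is outside $F_k$. So the name determines the visits to $F_{k+1}$.

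The name thus determines, for all $k$, the visits to $Z_k$ and the values of $\kappa_k$ at these visits. The letter of $x_*$ has not been used. By (d) and induction, the name determines the $\mathcal P_k$-itinerary for all $k$, hence the point.

Let $Y$ be the set of all names. If names of points $x_j$ converge and $x_j\to x$, then the limit is a name of $x$. Indeed the letter is locally constant away from $x_*$, and it is a sign near $x_*$. So $Y$ is a subshift, and the map sending a name to its point is a factor map onto $X$. The points in the orbit of $x_*$ have two names, and all other points have one.
\end{proof}

\subsection{The embedding}
\begin{proof}[Proof of Theorem \ref{unf}]
Fix $a\in\bigcap_kJ_k$. It is as close to $0$ as we wish, by the choice of $J_1$. By (\ref{close}), the sequences $(e_k^\cc)$ and $(e_k^\tr)$ converge in $\mathcal C^2(I)$ to the same function $e$, with $e''\le-1$ and $\max_Ie=0$. Let $v_*$ be its maximum point. Then
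\begin{equation}\label{quad}
|e(v)|\geq\tfrac12(v-v_*)^2\qquad\text{for all }v\in I .
\end{equation}

Define $\phi_k:X\to S$ by sending each return to $F_k$ to the orbit of its passage with boundary values $(v_*,v_*)$. In other words, for $x\in F_k$ and for $t\geq0$ less than the return time of $x$ to $F_k$,
$$\phi_k(T^tx)=f_a^t\big(v_*,A_{P^k_x}(v_*,v_*)\big).$$
The map $\phi_k$ is locally constant, and $\phi_k\circ T=f_a\circ\phi_k$ outside $T^{-1}F_k$.

We claim that $(\phi_k)$ converges uniformly. Let $j>k$ and $x\in F_k$. By (\ref{next}), $\phi_j$ sends the return of $x$ to $F_k$ to an orbit of the same passage $P^k_x$. Its boundary values are the abscissas of $\phi_j(x)$ and $\phi_j(T_kx)$. The abscissa $v$ of $\phi_j$ equals $v_*$ on $F_j$. On $F_i\setminus F_{i+1}$, with $k\le i<j$, it satisfies $|e_i^\tr(v)|\le2^{-i}$ by (\ref{junction}). By (\ref{quad}), on the whole set $F_k$ we get
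$$|v-v_*|\le\rho_k:=\sup_{i\geq k}\Big(2^{1-i}+2\max_I|e_i^\tr-e|\Big)^{1/2}.$$
Each point of the orbit of $P_x^k$ is a $C_0$-Lipschitz function of the boundary values. This is Proposition \ref{first} (ii) for $k=1$. It follows for all $k$ with the same constant, because the junctions in Proposition \ref{ren} (i) are $1$-Lipschitz. So $d(\phi_j,\phi_k)\le C_0\rho_k$ on $X$. As $\rho_k\to0$, the claim is proved.

The limit $\phi$ is continuous. It satisfies $\phi\circ T=f_a\circ\phi$ outside the single point $T^{-1}x_*$, hence everywhere.

It remains to prove that $\phi$ is injective. By Lemma \ref{name}, it is enough to recover a name of $x$ from the $f_a$-orbit of $\phi(x)$. The inclusions in Proposition \ref{first} (ii) involve compact sets, so they pass to the limit. Hence $T^tx\in F_1$ if and only if $f_a^t\phi(x)\in V$. The visits to $F_1$ determine the times at which the loops start, and Proposition \ref{first} (i) identifies these loops. We thus know all letters outside $F_1$.

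Assume that we know the visits to $F_1,\dots,F_k$ and the letters outside $F_k$. As in the proof of Lemma \ref{name}, they determine the visits to $F_{k+1}$. Let $T^tx\in F_k\setminus F_{k+1}$. By (\ref{junction}), for $j>k$ the abscissa of $\phi_j(T^tx)$ lies on the side of $\bar v_k$ given by the letter of $T^tx$. It also stays in a compact set which does not contain $\bar v_k$. So this letter is determined by the abscissa of $f_a^t\phi(x)$. By induction we recover every letter, and $\phi$ is injective.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The implication (i)$\Rightarrow$(ii) is Buzzi's theorem \cite{Buz}. For (iv)$\Rightarrow$(i), restrict the iterate of the H\'enon map to a closed disc containing the minimal set, and extend this restriction to a $\mathcal C^\infty$ diffeomorphism of the sphere.

Assume (ii). Then $\htop(T)$ is finite. By Lemma \ref{henon}, for suitable $b$ and $n$ the family $a\mapsto H_{a,b}^n$ unfolds a quadratic homoclinic tangency of a mixing hyperbolic set with entropy larger than $\htop(T)$. We may take $n=1$ when $\htop(T)<\log2$. Theorem \ref{unf} gives (iv), and Lemma \ref{name} gives (iii). Conversely, an extension as in (iii) is principal, because invariant probability measures give no mass to an infinite orbit. So (iii) implies (ii) by \cite{BFF,BD}.

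Finally, assume that $(X,T)$ embeds in $H_{a,b}$. On its set of bounded orbits in $\mathbb C^2$, the map $H_{a,b}$ has entropy $\log2$ and a unique measure of maximal entropy. The support of this measure contains saddle periodic points \cite{BLS}. Hence $\htop(T)\le\log 2$. By (ii), $T$ has a measure of maximal entropy. If $\htop(T)$ were equal to $\log2$, this measure would be the one above, and $X$ would contain a periodic point. So $\htop(T)<\log2$.
\end{proof}

\begin{remark}
The Jacobian $b$ in Lemma \ref{henon} depends only on $h$. So there is a single polynomial automorphism of $\R^3$, namely $(a,x,y)\mapsto(a,H_{a,b}(x,y))$ for a fixed small $b$, whose iterates contain a copy of every minimal Cantor set of every $\mathcal C^\infty$ diffeomorphism of a compact manifold.
\end{remark}

\begin{remark}
Minimality allows us to store all the small scales of $X$ near one point, which every orbit approaches. This is why one parameter is enough. A system with infinitely many non-expansive minimal subsets would need infinitely many tangencies at once. Our method does not decide which of these systems embed in a $\mathcal C^\infty$ diffeomorphism, and it does not treat minimal systems of positive dimension.
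\end{remark}

\appendix
\section{}
We prove Lemma \ref{chain}. For given boundary values, the map
$$(z_i)_{0<i<n}\mapsto\big(r_i(z_{i-1},z_i,z_{i+1})\big)_{0<i<n}$$
is a $\theta$-contraction of $\prod_{0<i<n}K_i$ for the supremum distance. So it has a unique fixed point, which depends continuously on $a$. If $\Delta$ is the distance between the solutions with boundary values $(v,v')$ and $(\tilde v,\tilde v')$, then
$$\Delta\le\theta\max\big(\Delta,|v-\tilde v|,|v'-\tilde v'|\big).$$
This gives the Lipschitz bound.

For a finite chain the solution is $\mathcal C^3$ by the implicit function theorem. For $j=2,3$ we differentiate the equations $j$ times with respect to the boundary values, and get
$$\max_i\|D^jz_i\|\le\theta\max_i\|D^jz_i\|+C_j .$$
Here $C_j$ depends only on the derivatives of the $r_i$ of order at most $j$ and on those of the $z_i$ of order less than $j$. So the second and third derivatives are bounded as stated, independently of the length of the chain. By the Arzel\`a--Ascoli theorem, uniform convergence and $\mathcal C^2$ convergence coincide on bounded subsets of $\mathcal C^3$. In particular the solution depends continuously on $a$ for the $\mathcal C^2$ topology.

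Let $(z_i)$ and $(\tilde z_i)$ satisfy the same first $m$ equations, with $z_0=\tilde z_0$. The numbers $\Delta_j=\max_{i\le j}|z_i-\tilde z_i|$ satisfy $\Delta_j\le\theta\Delta_{j+1}$ for $j\le m$. Therefore, if $D$ bounds the diameters of the $K_i$,
\begin{equation}\label{decay}
|z_i-\tilde z_i|\le D\,\theta^{m+1-i}\qquad\text{for }1\le i\le m .
\end{equation}

Given an infinite chain, keep its first $m$ equations and fix an arbitrary value for $z_{m+1}$. The solutions of these finite systems satisfy the above bounds on derivatives. By (\ref{decay}) each of their terms converges uniformly, hence for $\|\cdot\|_2$, to the corresponding term $z_i^\infty$. This proves (i) for infinite chains. It also shows that their solutions lie in the $\mathcal C^2$ closure of a fixed bounded subset of $\mathcal C^3$. This closure is compact in $\mathcal C^2$, so (ii) follows from (\ref{decay}) with $i=1$. The statements at the other end are obtained by reversing the indices. \qed

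\end{document}
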